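\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ba}{\mathbf{a}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\trdeg}{tr.deg}

\title{The sequential period conjecture for Anderson motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

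\begin{abstract}
We formulate and prove the function field analogue of Rosen's strong
sequential period conjecture, for every mixed or uniformizable Anderson
$\F_q[t]$-motive over a global function field. Thus every polynomial
congruence among the entries of the crystalline Frobenius that holds modulo
$v^n$ for almost all places $v$ has a motivic explanation. When the motivic
Galois group is connected, each nonzero motivic period has exactly the
predicted valuation at all but $O(q^{(1-\delta)d})$ places of degree $d$.
We deduce algebraic independence results for finite Carlitz multiple
polylogarithms and for zeta values at negative integers modulo primes.
The proof rests on a bound for generalized greatest common divisors of
truncated Frobenius products. The same bound shows that, at each place of
good reduction, the crystalline--de Rham periods have transcendence degree
at least the dimension of the motivic Galois group.
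\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

The purpose of this paper is to determine the congruences satisfied by the
$v$-adic periods of an Anderson motive as the place $v$ varies.

In characteristic zero, the crystalline Frobenius gives rise to two analogues
of Grothendieck's period conjecture. That of Ancona and Fr\u{a}\c{t}il\u{a}
\cite{AF} concerns one prime $p$. That of Rosen \cite{Ro} concerns all primes
at once. In its strong form, it predicts that a regular function on the
de Rham Galois group takes a value divisible by $p^n$ at the Frobenius
element, for all large $p$, exactly when it lies in the $n$-th step of the
Hodge filtration. Rosen shows that this implies the fullness of the Ogus
realization, the infinitude of non-Wieferich primes, and the absence of
polynomial congruences modulo almost all $p$ among the Bernoulli numbers
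$B_{p-3},B_{p-5},\dots$. Some of its first consequences have been proved
very recently \cite{Ba}, but the conjecture is open.

Over function fields, the period conjecture at $\infty$ is a theorem of
Papanikolas \cite{Pa}. At a fixed finite place, Chang, Wei and Yu \cite{CWY}
treated Carlitz motives with multiplication by a constant field extension;
see also \cite{We}. Matsuzuki \cite{Ma} compared the transcendence degrees of
$v$-adic and $\infty$-adic Carlitz multiple polylogarithms for $\deg v=1$,
and asked for a Tannakian description of $v$-adic periods. That work is our
starting point.

For varying $v$, Chang and Mishiba \cite{CM} introduced finite Carlitz
multiple polylogarithms, which lie in $\prod_v(A/v)/\bigoplus_v(A/v)$ with
$A=\F_q[\theta]$. Tsui \cite{Ts} bounded from above the dimensions of the
spaces of finite multiple zeta values. Finite algebraic numbers are studied
in \cite{MSU}, and Wilson and Wieferich primes in \cite{Th,CGL}. Here we prove
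a general lower bound, which shows that all relations in this ring among the
periods of a motive are motivic.

\subsection{The formulation of sequential periods}

Let $q$ be a power of a prime $p$, let $K=\F_q(\theta)$, and let $L$ be a
finite extension of $K$. The twist $f^{(i)}$ of a series or rational function
in $t$ is obtained by raising its coefficients to the power $q^i$.
An \emph{Anderson motive} $M$ of rank $r$ over $L$ is a free $L[t]$-module
with an isomorphism $\tau^*M\to M$ away from $t=\theta$. We fix a basis, so
that $M$ is given by a matrix $\Phi\in\GL_r(L[t,1/(t-\theta)])$.

We call $M$ \emph{mixed} if it is, up to isogeny, a successive extension of
pure motives. We call it \emph{uniformizable} if, for some embedding
$L\subset\mathbb{C}_\infty$ over $K$, the equation $\Psi=\Phi\Psi^{(1)}$ has
an invertible solution over the Tate algebra $\mathbb{T}_\infty$. Put
\[
 \Phi_{[n]}:=\Phi\Phi^{(1)}\cdots\Phi^{(n-1)},\qquad
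 \Phi_i:=\Phi^{(i)}|_{t=\theta}\quad(i\ge1),\qquad
 W_d:=\Phi_1\Phi_2\cdots\Phi_{d-1}.
\]

Degrees of places and divisors are taken over $\F_q$. Let $\cP$ be the set of
finite places $w$ of $L$ whose residue field $k_w$ is generated over $\F_q$ by
$\theta$. It omits only $O(q^{d/2})$ places of degree $d$, and it contains all
finite places if $L=K$. ``Almost all'' means all but finitely many.
For almost all $w\in\cP$, with $d=\deg w$, we have matrices
\[
 P_w:=W_d\bmod w\ \in\GL_r(k_w),\qquad
 F_w:=\lim_{m\to\infty}W_{m+d}W_m^{-1}\ \in\GL_r(L_w).
\]
The second is the crystalline Frobenius acting on the de Rham realization.
The entries of the first are the \emph{finite periods} of $M$. They define
elements of the $L$-algebra
\[
 \cA_L:=\prod_{w\in\cP}k_w\Big/\bigoplus_{w\in\cP}k_w .
\]

The Tannakian category $\langle M\rangle$ generated by $M$ has the two fibre
functors $\omega_0(M')=M'/(t-\theta)$ and
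$\omega_{\rm dR}(M')=\tau^*M'/(t-\theta)$. Put
\[
 G:=\underline{\rm Aut}^\otimes(\omega_{\rm dR}),\qquad
 T:=\underline{\rm Isom}^\otimes(\omega_0,\omega_{\rm dR}).
\]
These are closed subschemes of $\GL_{r,L}$, and $T$ is a torsor under the
motivic Galois group $G$. We have $P_w\in T(k_w)$ and $F_w\in G(L_w)$ for
almost all $w\in\cP$. In Definition~\ref{def:level} we attach to each nonzero
$f\in\cO(G)$ an integer $\nu(f)$, its \emph{Hodge level}. It is defined by the
Hodge--Pink lattice, without reference to any place.

\subsection{The main results}

Call a set of places \emph{sparse} if it has $O(q^{(1-\delta)d})$ elements of
degree $d$, for some $\delta>0$. A sparse set has density zero. In the
following statements $\delta$ depends only on the rank.

\begin{Theorem}\label{thm:finite}
Let $M$ be a mixed or uniformizable Anderson motive over $L$.
\begin{enumerate}
\item If $V\subset\GL_{r,L}$ is closed and $\dim V<\dim G$, then the set of
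$w\in\cP$ such that $P_w$ lies on the reduction of $V$ is sparse.
\item The finite period map $\cO(T)\to\cA_L$, $f\mapsto(f(P_w))_w$, is
injective.
\end{enumerate}
\end{Theorem}

\begin{Theorem}\label{thm:strong}
Let $M$ be as above, and let $0\ne f\in\cO(G)$.
\begin{enumerate}
\item We have $\ord_wf(F_w)\ge n$ for almost all $w\in\cP$ if and only if
$\nu(f)\ge n$.
\item If $G$ is connected, then $\ord_wf(F_w)=\nu(f)$ for all $w\in\cP$
outside a sparse set.
\end{enumerate}
\end{Theorem}

Theorem~\ref{thm:strong}(1) is the analogue of Rosen's strong conjecture.
That conjecture asks for the equality in (2) only at infinitely many primes.
One cannot replace ``sparse'' by ``finite'' (Example~\ref{ex:wilson}).
No reductivity or semisimplicity is assumed.

For example, we obtain in Corollary~\ref{cor:cmpl} the finite counterpart of
the main theorem of \cite{Ma}:
\[
 \dim L[\varpi^{\pm1},\ \Li(\ba)_{\cA}\mid\ba\in I]
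 =\trdeg_LL(\tilde\pi,\ \Li(\ba)_\infty\mid\ba\in I).
\]
Here $\tilde\pi$ is the Carlitz period and $\varpi$ is the finite period of the
Carlitz motive. Corollary~\ref{cor:zeta} is the analogue of the prediction on
Bernoulli numbers.

Both theorems follow from one inequality, Theorem~\ref{thm:gcd}. It has the
shape of the gcd bounds of Bugeaud, Corvaja and Zannier \cite{BCZ}, and it can
be summed over any set of good places. Summing over the places of degree $d$
gives Theorem~\ref{thm:finite}. Using a single place gives the transcendence
bound of Corollary~\ref{cor:oneplace}, which contains the inequality
established in \cite{Ma}, for $v$ of any degree.

The difficulty is that a polynomial in $W_d$ has degree of order $q^d$, and so
has room to vanish at every place of degree $d$. In the manner of Stepanov
\cite{Bo}, we construct an element of much smaller degree that vanishes at the
same places. We cut $W_d$ into a short head, a long middle and a short tail.
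The congruence $x^{q^d}\equiv x$ allows us to eliminate the tail, which
accounts for most of the degree. Eliminating the head makes the substitution
$t=\theta$ harmless. It then suffices to prove a zero estimate for the middle
part with $t$ a variable. For this we use invariant subvarieties, as is
customary in Mahler's method \cite{Ni}. The two theorems do not use the ABP
criterion.

\subsection{Organization of the paper}

Section~\ref{sec:review} recalls the motivic Galois group and compares it with
the geometric monodromy group. Section~\ref{sec:form} constructs the periods
and the Hodge level and gives examples. Sections~\ref{sec:zero} and
\ref{sec:gcd} contain the zero estimate and the main inequality, both for
arbitrary Anderson motives. Section~\ref{sec:concl} proves the main results
and their consequences.

\section{A brief review of motivic Galois groups}\label{sec:review}

Anderson motives over $L$ up to isogeny form a Tannakian category over
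$\F_q(t)$. The functor $M'\mapsto M'\otimes_{\F_q[t]}\F_q(t)$ is an exact
tensor functor to free modules over $L\otimes_{\F_q}\F_q(t)$; see
\cite{HJ,St}. Let $E$ be an $L$-algebra and let $y:L\to E$ be a homomorphism
of $\F_q$-algebras. We always extend $y$ to $L[t]$ by $y(t)=\theta$. Then
\[
 \omega_y(M'):=M'\otimes_{L[t],\,y}E
\]
is a fibre functor. The universal case is $E=L\otimes_{\F_q}L$, with
$y(x)=x\otimes1$ and with $L$ acting on the second factor. It gives a
$G$-torsor
\[
 \cT:=\underline{\rm Isom}^\otimes(\omega_y,\omega_{\rm dR})
 \subset\GL_{r,\,L\otimes L}.
\]
Write $g\mapsto g[d]$ for the specialization
$x\otimes x'\mapsto x^{q^d}x'$. It turns $\omega_y(M')$ into
$\tau^{d*}M'/(t-\theta)$. Hence $\cT[0]=T$. For $d\ge1$, the structure maps
give a tensor isomorphism $\tau^{d*}M'/(t-\theta)\to\omega_{\rm dR}(M')$ whose
matrix on $M$ is $W_d$. Therefore
\begin{equation}\label{eq:point}
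 W_d\in\cT[d](L).
\end{equation}

Let $\Gamma=\Gal(L^{\rm sep}/L)$ and
$\Gamma^0=\Gal(L^{\rm sep}/L\overline{\F}_q)$. By Lang's theorem there is
$\Psi\in\GL_r(L^{\rm sep}[[t]])$ with $\Psi=\Phi\Psi^{(1)}$. Its columns form a
basis of the $t$-adic Tate module. The formula $\gamma\Psi=\Psi\rho(\gamma)$
defines the Galois representation $\rho:\Gamma\to\GL_r(\F_q[[t]])$.
Let $G_t$ and $G_t^{\rm geo}$ be the Zariski closures of $\rho(\Gamma)$ and
$\rho(\Gamma^0)$ over $\F_q((t))$, and put
\[
 h:=\dim G_t^{\rm geo}.
\]

\begin{Theorem}[Stalder \cite{St}]\label{thm:stalder}
For every Anderson motive $M$ over $L$, the Tannakian group of
$\langle M\rangle$ with respect to the rational $t$-adic Tate module is $G_t$.
\end{Theorem}

Thus $G$ and $G_t$ become isomorphic over a common extension field.
In particular $G$ is smooth, and so are its torsors $T$ and $\cT$.

\begin{Lemma}\label{lem:h}
If $M$ is mixed or uniformizable, then $h=\dim G$.
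\end{Lemma}

\begin{proof}
Take a faithful representation $V$ of $G_t/G_t^{\rm geo}$. It is a subquotient
of the Tate module of a tensor construction $M'$ on $M$. The group $\Gamma$
acts on $V$ through $\Gamma/\Gamma^0\simeq\widehat{\mathbb{Z}}$, and it suffices
to show that the image is finite.

If $M$ is uniformizable, we may take $\Psi\in\GL_r(\mathbb{T}_\infty)$.
The decomposition group at $\infty$ acts by isometries, so its image under
$\rho$ has entries in $\F_q[[t]]\cap\mathbb{T}_\infty=\F_q[t]$. This image is
compact and countable, hence finite. Since the decomposition group has open
image in $\widehat{\mathbb{Z}}$, the claim follows.

Suppose that $M$, and hence $M'$, is mixed. Let $\lambda$ be an eigenvalue on
$V$ of the geometric Frobenius generating $\widehat{\mathbb{Z}}$. Take a place
$w$ of large degree $d$, above a prime $v$ of $A$. A positive power of
$\lambda$ is an eigenvalue of $\tau^d$ on the reduction at $w$ of a pure
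constituent of $M'$. The characteristic polynomial of $\tau^d$ has coefficients
in $\F_q[t,1/v(t)]$, and its constant term is a unit of that ring. By purity,
all its roots have the same absolute value at $\infty$. Using two different
primes $v$, we see that $\lambda$ is an algebraic unit over $\F_q[t]$ whose
conjugates have the same absolute value at $\infty$. Its norm is constant, so
this absolute value is $1$, and $\lambda\in\overline{\F}_q^\times$.
In characteristic $p$, a matrix whose eigenvalues are roots of unity has
finite order.
\end{proof}

\section{Formulation and examples of sequential periods}\label{sec:form}

Call a finite place $w$ \emph{good} if
$\Phi\in\GL_r(\cO_w[t,1/(t-\theta)])$. Choose $u\in L\setminus L^p$ with a pole
at every place that is infinite or not good. By Riemann--Roch, we may require
$u$ to be regular at any one prescribed good place. Let $R$ be the integral
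closure of $\F_q[u]$ in $L$, and let $X=\operatorname{Spec}R$. Fix $c_0\ge1$
with $(t-\theta)^{c_0}\Phi^{\pm1}\in\Mat_r(R[t])$, and put $c_1=c_0[L:K]$.

For a matrix $B$, let $\ord_wB$ be the least order of an entry. Let
$(B)_\infty$ be the least effective divisor bounding the poles of all the
entries. Since $\theta-\theta^{q^i}$ is squarefree in $A$, for $w\in X$ and
$i\ge1$ we have
\begin{equation}\label{eq:basic}
 \ord_w\Phi_i^{\pm1}\ge-c_0\ord_w(\theta-\theta^{q^i})\ge-c_1,
 \qquad \deg(\Phi_i^{\pm1})_\infty\ll q^i.
\end{equation}
Put $\ell_i=(\theta-\theta^q)\cdots(\theta-\theta^{q^i})$ and $\ell_0=1$.
If $w\in\cP\cap X$ has degree $d$, then $\ell_{d-1}$ is a unit at $w$, so $P_w$
is defined and invertible.

\subsection{Finite periods}

\begin{Lemma}\label{lem:components}
We have $P_w\in T(k_w)$ for almost all $w\in\cP$. Each connected component of
$T$ contains $P_w$ for a set of $w$ of positive Dirichlet density.
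\end{Lemma}

\begin{proof}
For fixed $g\in L\otimes L$ we have $g[\deg w]\equiv g[0]\pmod w$ for almost
all $w$. Apply this to the coefficients of a finite set of equations of $\cT$.
The first assertion then follows from \eqref{eq:point}.

The second assertion reduces to Artin motives, for which we argue as in
\cite{Ro2}. The component group of $G_t$ is $\Gal(L'/L)$ for a finite Galois
extension $L'$. Let $M_0=L'[t]$ be the motive whose structure map is the $q$-th
power map of $L'$. By Theorem~\ref{thm:stalder}, replacing $M$ by $M\oplus M_0$
changes neither $G$ nor $T$. Thus $T$ maps onto the torsor $T_0$ attached to
$M_0$, with geometrically connected fibres.

Both fibre functors send $M_0$ to $L'$. The scheme $T_0$ is the finite \'etale
scheme of algebra automorphisms of $L'$ commuting with $\Gal(L'/L)$, and its
closed points correspond to the conjugacy classes of this group. The image of
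$P_w$ in $T_0$ is the map $x\mapsto x^{q^{\deg w}}$ on the reduction of $L'$.
It lies on the component given by the Frobenius class of $w$, so Chebotarev's
theorem applies.
\end{proof}

\subsection{The comparison isomorphism and the Hodge level}

Let $w\in X$ have degree $d$. Let $\overline\Phi$ be the reduction of $\Phi$,
regarded as a matrix over $L_w(t)$ through $k_w\subset L_w$. Define
$\overline\Phi_i$ and $\overline W_m$ from $\overline\Phi$ as before. Comparing
numerators and denominators gives $\ord_w\overline\Phi_i^{\pm1}\ge-c_1$ and
\begin{equation}\label{eq:close}
 \ord_w(\Phi_i-\overline\Phi_i)\ge q^i-2c_1,\qquad
 \ord_w(\Phi_{d+i}-\Phi_i)\ge q^i-2c_1 .
\end{equation}
Hence $W_m\overline W_m^{-1}$ converges to a matrix $\Delta_w\in\GL_r(L_w)$,
and
\begin{equation}\label{eq:rate}
 \ord_w\big(\Delta_w-W_m\overline W_m^{-1}\big)\ge q^m-O(m).
\end{equation}
This is the crystalline--de Rham comparison matrix of \cite{HK}; see also
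\cite[\S3]{CWY} and \cite[\S3.2]{Ma}. Since
$\overline W_{m+d}=\overline W_{d+1}\overline W_m$, the limit defining $F_w$
exists and equals $\Delta_w\overline W_{d+1}\Delta_w^{-1}$. So $F_w$ is the
Frobenius of the reduction, transported to the de Rham realization.

These limits are compatible with tensor constructions, and with morphisms
whose source, target and matrix are integral at $w$. The group $G$ is the
stabilizer of finitely many subobjects of tensor constructions on $M$.
Therefore $F_w\in G(L_w)$ for almost all $w$.

Now let $\cO$ be the local ring of $L\otimes_{\F_q}L$ at the kernel of
multiplication. It is a discrete valuation ring with uniformizer
$\varepsilon=y(u)-u$ and completion $L[[\varepsilon]]$. For $i\ge1$, the matrix
$y(\Phi^{(i)})$ lies in $\GL_r(\cO)$ and is congruent to $\Phi_i$ modulo
$\varepsilon^{q^i}$. It follows that
\[
 H_m:=y(\Phi_{[m]})\,W_m^{-1}\in\GL_r(\cO[1/\varepsilon])
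\]
converges to a matrix $H=y(\Phi)H'$ with $H'\in\GL_r(L[[\varepsilon]])$ and
$H'\equiv1\pmod{\varepsilon^q}$.

This construction is compatible with tensor products. It is also functorial,
because $y(B^{(m)})\equiv B^{(m)}|_{t=\theta}\pmod{\varepsilon^{q^m}}$ for every
matrix $B$ over $L[t]$. Thus $H$ is a tensor isomorphism
$\omega_{\rm dR}\to\omega_y$ over $L((\varepsilon))$, and $P\mapsto PH$ is an
isomorphism from $\cT$ to $G$ over that field.

\begin{Definition}\label{def:level}
For $0\ne f\in\cO(G)$, put $f^H(P)=f(PH)$. The \emph{Hodge level} $\nu(f)$ is
the largest integer $n$ with
$f^H\in\varepsilon^n\cO(\cT_{L[[\varepsilon]]})$. The \emph{initial form} of
$f$ is the nonzero function
$\ini(f):=\varepsilon^{-\nu(f)}f^H\bmod\varepsilon$ on $T$.
\end{Definition}

The level is finite. Indeed, $\cT$ is smooth, so it becomes trivial over
$L'[[\varepsilon]]$ for a finite extension $L'$ of $L$, and
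$\cO(G)\otimes_LL'[[\varepsilon]]$ is $\varepsilon$-adically separated.

To compare with \cite{Ro}, note that $H^{-1}\omega_y(M)$ is the Hodge--Pink
lattice $y(\Phi)^{-1}\omega_y(M)$, carried to
$\omega_{\rm dR}(M)((\varepsilon))$ by $H'^{-1}$. A matrix coefficient
$g\mapsto\lambda(g\alpha)$ has level at least $n$ as soon as $\alpha$ lies in
$\varepsilon^n$ times this lattice. This replaces the condition that $\alpha$
lie in the $n$-th step of the Hodge filtration. For instance, if $L=K$ and
$\Phi=(t-\theta)^n$, then the coordinate function has level $n$ and $F_v=v^n$.

\begin{Proposition}\label{prop:leading}
Let $0\ne f\in\cO(G)$. For almost all $w\in\cP$, with $d=\deg w$, the element
$u^{q^d}-u$ is a uniformizer at $w$ and
\[
 (u^{q^d}-u)^{-\nu(f)}f(F_w)\equiv\ini(f)(P_w)\pmod w .
\]
\end{Proposition}

\begin{proof}
The first assertion holds whenever $w\in X$ is unramified over $\F_q[u]$.
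Put $n=\nu(f)$ and lift $f$ to a function on $\GL_r$. We have
$W_dH_m[d]=W_{m+d}W_m^{-1}$, which tends to $F_w$. By \eqref{eq:basic} and
\eqref{eq:close}, the difference
\[
 H_{i+1}[d]-H_i[d]=\Phi_d\cdots\Phi_{d+i-1}(\Phi_{d+i}-\Phi_i)W_{i+1}^{-1}
\]
has order at least $q^i-(2i+2)c_1$. So the convergence is uniform in $w$.
For $d>m$, the only factor of $W_dH_m[d]$ that may fail to lie in
$\GL_r(\cO_w)$ is $\Phi_d$. Hence this matrix and its inverse have order at
least $-c_1$. We can therefore fix $m$ so large that
\[
 f(F_w)\equiv f(W_dH_m[d])\pmod{w^{n+1}}\quad\text{for almost all }w\in\cP,
\]
and also $f(PH)\equiv f(PH_m)\pmod{\varepsilon^{n+1}}$.

By faithful flatness of $\cO\to L[[\varepsilon]]$, we have on
$\cT_{\cO[1/\varepsilon]}$ an identity
\[
 f(PH_m)=\varepsilon^n\big(f_0(P)+\varepsilon f_1(P)\big),
\]
where $f_0\in L[\GL_r]$ lifts $\ini(f)$ and $f_1\in\cO[\GL_r]$. It involves only
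finitely many elements $g\in\cO$. For almost all $w$, each $g[d]$ is defined
and integral at $w$. Specialize the identity at the point \eqref{eq:point} and
use $\varepsilon[d]=u^{q^d}-u$.
\end{proof}

\subsection{Examples}

\begin{Example}\label{ex:cmpl}
For the Carlitz motive $\Phi=t-\theta$ we have $W_d=\ell_{d-1}$. Its finite
period is $\varpi=(v'(\theta)\bmod w)_w$, where $v\in A$ is the monic prime
below $w$.

Fix an embedding $L\subset\mathbb{C}_\infty$. Consider tuples
$\ba=((s_1,a_1),\dots,(s_m,a_m))$, where $s_k\ge1$ and the coefficients of
$a_k\in L[t]$ have absolute value less than $|\theta|_\infty^{s_kq/(q-1)}$. Put
\[
 \Li_{<d}(\ba):=\sum_{d>i_1>\cdots>i_m\ge0}\ \prod_{k=1}^m
 \frac{a_k^{(i_k)}|_{t=\theta}}{\ell_{i_k}^{s_k}} .
\]
Let $\Li(\ba)_\infty$ be its limit in $\mathbb{C}_\infty$, and let
$\Li(\ba)_\cA=(\Li_{<\deg w}(\ba)\bmod w)_w$. When the $a_k$ do not involve
$t$, these are the $\infty$-adic and the finite Carlitz multiple
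polylogarithms \cite{CM}.

As in \cite[\S2]{Ma}, let $\Phi_\ba$ be the matrix indexed by $0,\dots,m$ whose
$k$-th row is $(t-\theta)^{-s_1-\cdots-s_k}$ times the row with $a_k$ in
column $k-1$ and $1$ in column $k$. For $i\le j$, the $(j,i)$ entry of its
matrix $W_d$ is
\begin{equation}\label{eq:entries}
 \ell_{d-1}^{-s_1-\cdots-s_i}\,
 \Li^+_{<d}\big((s_{i+1},a_{i+1}),\dots,(s_j,a_j)\big).
\end{equation}
Here $\Li^+_{<d}$ is the sum restricted to positive indices, and it equals $1$
for the empty tuple. If $\ba'$ is $\ba$ with its last pair removed, then
\begin{equation}\label{eq:plus}
 \Li_{<d}(\ba)=\Li^+_{<d}(\ba)+a_m(\theta)\Li^+_{<d}(\ba').
\end{equation}

Let $I$ be a finite set of nonempty tuples, closed under taking nonempty
consecutive subtuples. Let $M_I$ be the direct sum of the Carlitz motive and
the motives given by $\Phi_\ba$ for $\ba\in I$. It is mixed and uniformizable.
Papanikolas' theorem \cite[Theorem 5.2.2]{Pa}, applied as in \cite{Mi} and
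\cite[\S2]{Ma}, says that its group satisfies
\begin{equation}\label{eq:pap}
 \dim G=\trdeg_LL(\tilde\pi,\ \Li(\ba)_\infty\mid\ba\in I).
\end{equation}
\end{Example}

\begin{Example}\label{ex:wilson}
Let $p$ be odd, $L=K$ and
$\Phi=\left(\begin{smallmatrix}t-\theta&0\\1&t-\theta\end{smallmatrix}\right)$.
This motive is uniformizable with $G\simeq\mathbb{G}_m\times\mathbb{G}_a$
\cite{Mau}. The lower left entry of $P_v$ is $v''(\theta)/2$. It vanishes
exactly at the Wilson primes \cite{Th}, of which there are infinitely many
\cite{SSTT}. So the exceptional sets in our results can be infinite.
\end{Example}

\section{A zero estimate for Frobenius products}\label{sec:zero}

In this section and the next, $M$ is any Anderson motive with $h\ge1$.
Let $\F=\F_{q^e}$ be the constant field of $L$. For a set $S$ of matrix
positions, $B_S$ denotes the tuple of the corresponding entries of $B$.

\begin{Proposition}\label{prop:zero}
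Put $c=2^{-2r^2-2}$. For every sufficiently large multiple $n$ of $e$, there is
a set $S$ of $h$ positions with the following property. No nonzero polynomial
in $h+2$ variables over $\F_q(t)$, of total degree at most $q^{cn}$, vanishes at
$\big(u,\,u^{q^n},\,(\Phi_{[n]})_S\big)$.
\end{Proposition}

Let $k$ be an algebraic closure of $\F(t)$. Then $X_k=X\times_\F k$ is an
irreducible curve. We embed it in an affine space by means of generators of
the $\F$-algebra $R$, one of which is $u$. We regard $\Phi_{[n]}$ as a
matrix of rational functions on $X_k$, with $t$ a constant. Consider the
rational self-map
\[
 \kappa(x_1,x_2,W)=
 \big(x_1^{q^e},\ x_2^{q^e},\ \Phi_{[e]}(x_1)^{-1}\,W\,\Phi_{[e]}(x_2)\big)
\]
of $\mathbb{X}:=X_k\times X_k\times\Mat_r$. It is injective on the open set
where both matrices $\Phi_{[e]}(x_i)$ are defined and invertible. For an
irreducible subvariety $Y$ meeting this open set, $\kappa(Y)$ denotes the
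closure of the image. It has the same dimension as $Y$.

\begin{Lemma}\label{lem:invariant}
Let $Y\subset\mathbb{X}$ be an irreducible closed subvariety that dominates
$X_k\times X_k$ and on which $\det W$ is not identically zero.
If $\kappa(Y)=Y$, then $\dim Y\ge h+2$.
\end{Lemma}

\begin{proof}
The variety $Y$ is defined over a finite extension $k'$ of $\F(t)$. Completing
at a place above $t=0$, we embed $k'$ over $\F$ in $\F_{q^{e'}}((s))$, where
$e\mid e'$. Put
\[
 \Omega:=\operatorname{Frac}\big(L^{\rm sep}\otimes_{\overline{\F}_q}
 L^{\rm sep}\big)((s)).
\]
Let $\sigma$ raise the coefficients of a series in $\Omega$ to the power
$q^{e'}$. Its fixed field is $\Omega^\sigma=\F_{q^{e'}}((s))$. The function
field of $X\times X$ over $k'$ embeds in $\Omega$. The two copies of
$L^{\rm sep}$ give matrices $\Psi_1,\Psi_2\in\GL_r(\Omega)$ with
$\Psi_i=\Phi_{[e']}(x_i)\,\sigma(\Psi_i)$.

Let $J\subset\Omega[W]$ be generated by the ideal of the generic fibre of $Y$.
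It defines a scheme of dimension $\dim Y-2$. Since $Y$ is invariant under
$\kappa^{e'/e}$, the ideal $J$ is stable under the $\sigma$-semilinear ring
endomorphism given by $W\mapsto\Phi_{[e']}(x_1)^{-1}W\Phi_{[e']}(x_2)$.
This endomorphism fixes the new coordinates
\[
 W':=\Psi_1^{-1}W\Psi_2 .
\]
A $\sigma$-stable subspace of $\Omega^m$ has a basis fixed by $\sigma$, namely
its reduced echelon basis. Applying this to the elements of $J$ of bounded
degree, we see that $J$ is generated by $J_0:=J\cap\Omega^\sigma[W']$.

Let $\gamma\in\Gamma^0$ act on $\Omega[W]$ through the first copy of
$L^{\rm sep}$, fixing $s$ and $W$. It fixes $\Omega^\sigma$ and the function
field of $X\times X$, so it preserves $J$. It sends $W'$ to
$\rho(\gamma)^{-1}W'$. Thus the zero set of $J_0$ is stable under left
multiplication by $\rho(\Gamma^0)$, and hence by $G_t^{\rm geo}$. This zero set
contains an invertible matrix, so its dimension is at least $h$.
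\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:zero}]
We use two facts on degrees of affine varieties \cite{He}. The degrees of the
components of $Y\cap Y'$ sum to at most $\deg Y\deg Y'$. A linear projection
does not increase the degree. Applied to the graph of $\kappa$ over $Y$, they
give $\deg\kappa(Y)\ll\deg Y$. Implied constants are independent of $n$ and $Y$.

Let $C_n\subset\mathbb{X}$ be the closure of the curve
$x\mapsto(x,x^{q^n},\Phi_{[n]}(x))$. The identity
$\Phi_{[e]}^{-1}\Phi_{[n]}\Phi_{[e]}^{(n)}=\Phi_{[n]}^{(e)}$ shows that
$\kappa(C_n)=C_n$.

Suppose that the assertion fails for $n$. Then for each of the at most
$2^{r^2}$ sets $S$ there is a nonzero polynomial $Q_S$, of degree at most
$q^{cn}$, such that $Q_S(u(x_1),u(x_2),W_S)$ vanishes on $C_n$. Let
$Y_0\supset C_n$ be an irreducible component of the common zero set of these
functions in $\mathbb{X}$. Then $\deg Y_0\ll q^{2^{r^2}cn}$.

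As long as $\kappa(Y_i)\ne Y_i$, let $Y_{i+1}$ be a component of
$Y_i\cap\kappa(Y_i)$ containing $C_n$. Then $\dim Y_{i+1}<\dim Y_i$ and
$\deg Y_{i+1}\ll(\deg Y_i)^2$. After at most $r^2+1$ steps we reach an
irreducible variety $Y$ with
\[
 C_n\subset Y\subset Y_0,\qquad\kappa(Y)=Y,\qquad
 \deg Y\ll q^{2^{2r^2+1}cn}=q^{n/2}.
\]
Project $Y$ to the plane by $(u_1,u_2)=(u(x_1),u(x_2))$. The closure of the
image is irreducible, has degree at most $\deg Y$, and contains the curve
$u_2=u_1^{q^n}$ of degree $q^n$. For large $n$ it is therefore the whole plane.

So $Y$ dominates $X_k\times X_k$, and Lemma~\ref{lem:invariant} gives
$\dim Y\ge h+2$. Hence $u_1,u_2$ and some $h$ entries $W_S$ are algebraically
independent on $Y$. This contradicts the vanishing of $Q_S$ on $Y$.
\end{proof}

\section{A bound for generalized greatest common divisors}\label{sec:gcd}

Let $U$ be a variable and $P$ an $r\times r$ matrix of variables. Let
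$J\subset L[U,P]$ be a proper ideal with
\[
 \dim L[U,P]/J<h .
\]
Fix a monic Gr\"obner basis $g_1,\dots,g_m$ of $J$, for a monomial order
refining the total degree. Let $\mathfrak{E}$ be an effective divisor bounding
the poles of its coefficients. In this section, implied constants depend only
on $L$, $\Phi$, $u$ and the $g_k$.

\begin{Theorem}\label{thm:gcd}
Put $\delta=c/(12(r^2+2))$. Let $d$ be a sufficiently large multiple of $e$,
and let $B\in\GL_r(L)$ satisfy $\deg(B^{\pm1})_\infty\le q^{\delta d}$.
For $w\in X$ put
\[
 b_w:=\ord_w\ell_{d-1}+\ord_w\big((B)_\infty+(B^{-1})_\infty+\mathfrak{E}\big).
\]
Then, for every finite set $\Sigma$ of places in $X$,
\[
 \sum_{w\in\Sigma}\deg w\cdot
 \Big(\min_k\ord_wg_k\big(u^{q^d},W_dB\big)-q^{d/2}b_w\Big)
 \le O\big(q^{(1-\delta)d}\big).
\]
\end{Theorem}

\begin{proof}
Let $j$ be the largest multiple of $e$ with $j\le\delta d$, and put
\[
 N=q^{3j},\qquad a=4j,\qquad n=d-2a,\qquad D=N^{r^2+2}.
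\]
Then $e\mid n$, $n\ge d/2$ and $D\le q^{cd/4}$. Let $S$ be given by
Proposition~\ref{prop:zero} for $n$. The decomposition into head, middle and
tail is
\begin{equation}\label{eq:cut}
 W_d=W_a\cdot\Phi_{[n]}^{(a)}\big|_{t=\theta}\cdot
 \Phi_{[a]}^{(a+n)}\big|_{t=\theta}.
\end{equation}
Let $\mathcal{V}$ be the space of polynomials $Q\in\F_q[t,Z_1,Z_2,W_S]$ with
\[
 \deg_tQ<N,\qquad\deg_{Z_1}Q<D,\qquad\deg_{Z_2}Q<N,\qquad\deg_{W_S}Q\le N,
\]
the last degree being the total degree. Then
$\dim_{\F_q}\mathcal{V}\ge DN^{h+2}/h!$. For $Q\in\mathcal{V}$ put
\[
 \xi_0:=Q\big(t,u,u^{q^n},(\Phi_{[n]})_S\big)\in L(t),\qquad
 \xi:=\xi_0^{(a)}\big|_{t=\theta}\in L .
\]

\smallskip\noindent
\emph{Step 1. If $Q\neq0$, then $\xi\ne0$ and
$\deg(\xi)_\infty\ll q^{(1-\delta)d}$.}

Since $3D\le q^{cn}$, Proposition~\ref{prop:zero} gives $\xi_0\ne0$.
Multiplying $\xi_0$ by $\prod_{0\le i<n}(t-\theta^{q^i})^{c_0N}$, we obtain a
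nonzero polynomial in $L[t]$ of degree $O(Nd)$. Its $a$-th twist has
coefficients in $L^{q^a}$. Now $[L:L^{q^a}]=q^a$ and
$K\subset L^{q^a}(\theta)$, so $\theta$ has degree at least $q^a/[L:K]$ over
$L^{q^a}$. Since $Nd=o(q^a)$, the twisted polynomial does not vanish at
$\theta$. Hence $\xi\ne0$. By \eqref{eq:basic},
\[
 \deg(\xi)_\infty\ll N+Dq^a+Nq^{a+n}\ll q^{d-j}\ll q^{(1-\delta)d}.
\]

\smallskip\noindent
\emph{Step 2. Elimination of the head and the tail.}

Put $\Lambda=\prod_{0\le i<a}(t-\theta^{q^i})^{c_0}$ and
$\Theta=\Lambda\Phi_{[a]}^{-1}\in\Mat_r(R[t])$. We work in the $L$-algebra
$R\otimes_{\F_q}L$, with $y(x)=x\otimes1$ for $x\in R$ and $y(t)=\theta$ as
before. Define a polynomial in $P$ over this algebra by
\[
 E(P):=y(\Lambda)^N\,Q\Big(\theta,\ u^{q^a},\ y(u),\
 \big(W_a^{-1}PB^{-1}y(\Theta)\big)_S\big/y(\Lambda)\Big).
\]
The denominators cancel formally, because $\deg_{W_S}Q\le N$.

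Let $(\eta_l)$ be a basis of $R$ over $\F_q[u]$. The elements $\eta_lu^i$ with
$0\le i<q^a$ form a basis of $R$ over $\F_q[u^{q^a}]$. So we can write uniquely
\begin{equation}\label{eq:expand}
 E(P)=\sum_{l}\sum_{0\le i<q^a}y(\eta_lu^i)\,E_{l,i}\big(y(u)^{q^a},P\big),
 \qquad E_{l,i}\in L[U,P].
\end{equation}
Each $E_{l,i}$ depends $\F_q$-linearly on $Q$.

To bound its degree, define the size of $\sum_lf_l(u)\eta_l\in R$ to be
$\max_l\deg f_l$. The size of a product of two elements exceeds the sum of
their sizes by at most a constant. Hence $\Lambda$ and $\Theta$ have
coefficients of size $O(q^a)$. Their degree in $t$ is $O(a)$. It follows that
$E_{l,i}$ has total degree $O(N)$. The poles of its coefficients are bounded by
\[
 \mathfrak{D}:=Dq^a(u)_\infty+
 N\big(c_2\,a\,(\theta)_\infty+(W_a^{-1})_\infty+(B^{-1})_\infty\big)
\]
for a suitable constant $c_2$, and $\deg\mathfrak{D}\ll Dq^a$ by
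\eqref{eq:basic}.

\smallskip\noindent
\emph{Step 3. There is $Q\ne0$ in $\mathcal{V}$ such that every $E_{l,i}$ lies
in $J$.}

There are $O(N^{r^2+1})$ monomials of degree $O(N)$ in $U$ and $P$, hence at
most $D$ when $d$ is large. So the division of $E_{l,i}$ by the $g_k$ ends
after at most $D$ steps. Each step enlarges the bound for the poles by at most
$\mathfrak{E}$. We obtain
\begin{equation}\label{eq:divide}
 E_{l,i}=\sum_kA_{l,i,k}\,g_k+E'_{l,i},
\end{equation}
where $A_{l,i,k}$ and $E'_{l,i}$ have degree $O(N)$ and coefficients in the
Riemann--Roch space of $\mathfrak{D}+D\mathfrak{E}$. This space has dimension
$O(Dq^a)$ over $\F_q$.

The remainder $E'_{l,i}$ depends linearly on $Q$. It is a combination of
standard monomials of degree $O(N)$. There are $O(N^{h-1})$ of these, since
$\dim L[U,P]/J\le h-1$. There are $O(q^a)$ pairs $(l,i)$. The vanishing of all
the remainders therefore imposes
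\[
 O\big(q^a\cdot N^{h-1}\cdot Dq^a\big)=O\big(q^{-j}DN^{h+2}\big)
\]
linear conditions over $\F_q$. For large $d$ this is less than
$\dim\mathcal{V}$. We fix a nonzero solution $Q$.

\smallskip\noindent
\emph{Step 4. The zeros of $\xi$.}

Specialize $y(x)$ to $x^{q^{a+n}}$ for $x\in R$, and $P$ to $W_dB$.
By \eqref{eq:cut}, the polynomial $E$ becomes $\lambda^N\xi$, where
$\lambda=\prod_{d-a\le i<d}(\theta-\theta^{q^i})^{c_0}$. The point
$(y(u)^{q^a},P)$ becomes $z:=(u^{q^d},W_dB)$. So \eqref{eq:expand} and
\eqref{eq:divide} give
\[
 \lambda^N\xi=\sum_{l,i,k}(\eta_lu^i)^{q^{a+n}}A_{l,i,k}(z)\,g_k(z).
\]
Let $w\in X$. The elements $u$, $\theta$ and $\eta_l$ are integral at $w$.
By \eqref{eq:basic} and the definition of $b_w$,
\[
 \ord_w\lambda\le c_0b_w,\qquad\ord_wz\ge-c_0b_w,\qquad
 \ord_w(\mathfrak{D}+D\mathfrak{E})\ll Db_w .
\]
Since $N\le D=o(q^{d/2})$, we conclude that
\[
 \ord_w\xi\ge\min_k\ord_wg_k(z)-q^{d/2}b_w .
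\]
Finally, $\sum_{w\in\Sigma}\deg w\cdot\ord_w\xi\le\deg(\xi)_\infty$ because
$\xi\ne0$. Step 1 completes the proof.
\end{proof}

\section{Conclusions}\label{sec:concl}

\subsection{The proofs of the main results and algebraic independence
consequences}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
(1) We may assume that $V$ is nonempty. By Lemma~\ref{lem:h}, $\dim V<h$.
Apply Theorem~\ref{thm:gcd} to the ideal $J$ of $\{u\}\times V$, with $B=1$.
Let $\Sigma$ be the set of $w\in\cP$ of degree $d$ such that $P_w$ lies on the
reduction of $V$. If $\Sigma$ is nonempty, then $e\mid d$. For large $d$, each
$w\in\Sigma$ lies in $X$ and has $b_w=0$. Moreover $u^{q^d}\equiv u\pmod w$, so
every $g_k(u^{q^d},W_d)$ vanishes modulo $w$. Hence
$d\cdot\#\Sigma\ll q^{(1-\delta)d}$.

(2) The scheme $T$ is smooth, so its connected components are integral, of
dimension $\dim G$. A nonzero $f\in\cO(T)$ is nonzero on some component $T'$.
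By Lemma~\ref{lem:components}, $P_w$ lies on $T'$ for a set of $w$ of positive
density. By (1), it lies on $T'\cap\{f=0\}$ only for a sparse set of $w$.
So $f(P_w)\ne0$ for infinitely many $w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strong}]
By Proposition~\ref{prop:leading}, we have $\ord_wf(F_w)\ge\nu(f)$ for almost
all $w\in\cP$, with equality exactly when $\ini(f)(P_w)\ne0$.
By Theorem~\ref{thm:finite}(2), equality holds infinitely often. This proves
(1). If $G$ is connected, then $T$ is integral, and (2) follows from
Theorem~\ref{thm:finite}(1) applied to the zero set of $\ini(f)$.
\end{proof}

\begin{Corollary}\label{cor:cmpl}
Let $I$ be as in Example~\ref{ex:cmpl}. The subalgebra
$L[\varpi^{\pm1},\Li(\ba)_\cA\mid\ba\in I]$ of $\cA_L$ has Krull dimension
\[
 \trdeg_LL(\tilde\pi,\ \Li(\ba)_\infty\mid\ba\in I).
\]
Suppose that $\tilde\pi$ and the $\Li(\ba)_\infty$ are algebraically
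independent. Then, for every nonzero polynomial $f$ over $L$, the element
$f(\varpi,(\Li(\ba)_\cA)_{\ba\in I})$ vanishes only at a sparse set of places.
\end{Corollary}

\begin{proof}
By \eqref{eq:entries} and \eqref{eq:plus}, the algebra is the image of the
finite period map of $M_I$. By Theorem~\ref{thm:finite}(2) it is isomorphic to
$\cO(T)$, and \eqref{eq:pap} gives its dimension.

The same formulas express $W_d$ as the value at
$(\ell_{d-1},(\Li_{<d}(\ba))_\ba)$ of a fixed morphism
$\mathbb{G}_m\times\mathbb{A}^I\to\GL_r$. Let $V$ be the closure of the image
of $\{f=0\}$. Under the hypothesis, $\dim V\le\#I<\dim G$, so
Theorem~\ref{thm:finite}(1) applies.
\end{proof}

The hypothesis holds for logarithms of $A$-linearly independent points of the
Carlitz module \cite{Pa}, and for the families of higher depth in \cite{Mi}.
For zeta values it gives the following statement. Recall that
$\zeta_A(-k)=\sum_{i\ge0}\sum_aa^k\in A$ for $k\ge1$, where $a$ runs over the
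monic polynomials of degree $i$.

\begin{Corollary}\label{cor:zeta}
Let $s_1,\dots,s_m$ be distinct positive integers, none divisible by $p$ or by
$q-1$. Let $0\ne f\in A[X_1,\dots,X_m]$. Then the primes $v$ of $A$ that divide
\[
 f\big(\zeta_A(s_1+1-q^{\deg v}),\dots,\zeta_A(s_m+1-q^{\deg v})\big)
\]
form a sparse set.
\end{Corollary}

\begin{proof}
Let $d=\deg v$ be large and put $k=q^d-1-s$. The inner sum in $\zeta_A(-k)$
vanishes for $i\ge d$, because $k<q^i-1$. Hence $\zeta_A(-k)$ is congruent
modulo $v$ to the sum of $a^{-s}$ over the monic $a$ of degree less than $d$.
By \cite{AT}, this sum is a fixed nonzero multiple of $\Li_{<d}((s,a_s))$, where
$a_s\in A[t]$ is an Anderson--Thakur polynomial. That polynomial satisfies the
bound in Example~\ref{ex:cmpl}. By \cite{CY}, the values
$\tilde\pi,\zeta_A(s_1),\dots,\zeta_A(s_m)$ are algebraically independent.
Now apply Corollary~\ref{cor:cmpl}.
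\end{proof}

Next comes a strong form of the analogue of Ogus' conjecture.

\begin{Corollary}
Let $M$ be mixed or uniformizable, with $G$ connected, and let
$\alpha,\beta\in\omega_{\rm dR}(M)$. Suppose that
$\ord_w(F_w\alpha-\beta)\to\infty$ along a subset of $\cP$ that is not sparse.
Then $\alpha=\beta$, and $\alpha$ is an $L$-linear combination of classes of
morphisms $\mathbf{1}\to M$.
\end{Corollary}

\begin{proof}
By Theorem~\ref{thm:strong}(2), each coordinate of $g\mapsto g\alpha-\beta$ is
zero on $G$. So $\alpha=\beta$ is $G$-invariant, and Tannakian duality gives
the claim.
\end{proof}

Finally, we apply Theorem~\ref{thm:gcd} at a single place.

\begin{Corollary}\label{cor:oneplace}
Let $M$ be mixed or uniformizable, and let $w$ be any good place. Then
$\trdeg_LL(\Delta_w)\ge\dim G$.
\end{Corollary}

\begin{proof}
After a constant field extension, which changes neither side, we have
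$k_w=\F$. Choose $u$ regular at $w$, with residue $\bar u\in\F$. Suppose that
the transcendence degree is less than $\dim G=h$. Let $J$ be the ideal of
polynomials vanishing at $(\bar u,\Delta_w)$. Take $\Sigma=\{w\}$ and
$B=\overline W_d^{-1}$, where $d$ is a large multiple of $e$.

The matrices $\overline\Phi_i$ take finitely many values, so
$\deg(B^{\pm1})_\infty$ and $b_w$ are $O(d)$. By \eqref{eq:rate},
$\ord_wg_k(u^{q^d},W_dB)\ge q^d-O(d)$. Theorem~\ref{thm:gcd} now gives
$q^d\ll dq^{d/2}+q^{(1-\delta)d}$, which is false for large $d$.
\end{proof}

Take $L=K$ and $M=M_I$, with all $a_k\in K$ of positive valuation at $v$.
Then $\overline\Phi$ is diagonal. By \eqref{eq:entries} and \eqref{eq:plus},
the field $K(\Delta_v)$ is generated by the $v$-adic limits $\Li(\ba)_v$ and
the period of the Carlitz motive. Hence
\[
 \trdeg_KK(\Li(\ba)_v\mid\ba\in I)\ \ge\
 \trdeg_KK(\tilde\pi,\ \Li(\ba)_\infty\mid\ba\in I)-1 .
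\]
For $\deg v=1$, this is the inequality proved in \cite{Ma}.

\subsection{Future research}

We have not tried to optimize $\delta$. It would be interesting to know
whether it can be taken independent of the rank, and to describe the
subvarieties whose exceptional set is infinite, as in Example~\ref{ex:wilson}.
One may also ask whether $\ord_wf(F_w)$ is bounded on the exceptional places
at which it is finite. Our argument depends on the factorization
\eqref{eq:cut}, and it does not apply to Rosen's conjecture over number fields.

\end{document}
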